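# The de Rham complex with divided powers determines the integral homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1975–76 Grothendieck studied an integral version $D(X)$ of Sullivan's polynomial forms, built from divided powers, and he suggested that it might recover simply connected homotopy types. We prove this for all connected nilpotent spaces of finite type. The underlying commutative dg ring of $D(X)$, up to quasi-isomorphism and with no further structure, is enough. With its weight grading, and over any coefficient ring, $D(X)$ determines the $E_\infty$ cochain algebra of an arbitrary space. We also show that the functor $D$ is faithful but not full.

## 1. Introduction

Let $\Gamma=\mathbb Z\langle t\rangle\subset\mathbb Q[t]$ be the divided power ring, with basis $t^{[w]}=t^w/w!$. Put

$$D_n=\mathbb Z\langle x_0,\dots,x_n\rangle\otimes\Lambda(dx_0,\dots,dx_n)\big/\big(\textstyle\sum dx_i\big),\qquad d\,x_i^{[a]}=x_i^{[a-1]}dx_i .$$

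This is a commutative dg $\Gamma$-algebra via $t=\sum x_i$. It has a second grading, the *weight*, in which $x_i^{[a]}$ has weight $a$ and $dx_i$ has weight $1$. The formula $\alpha^*x_i=\sum_{\alpha(j)=i}x_j$ makes $D_\bullet$ simplicial. For a simplicial set $X$ and a commutative ring $k$, the *de Rham complex with divided powers* is

$$D(X;k)=\bigoplus_{w\ge0}\mathrm{sSet}(X,\;k\otimes D_{\bullet,w}),\qquad D(X)=D(X;\mathbb Z).$$

It is a strictly commutative dg ring.

This complex was the subject of Grothendieck's last public lecture at the IHÉS. In *Pursuing Stacks* [Gr] he writes that this structure, or its dual, "might well turn out to be" what is "needed for recovering homotopy types – or at any rate 1-connected ones". To my knowledge the question has remained open.

### Previous results

Sullivan's forms determine nilpotent rational homotopy types of finite type [Su, BG]. Cartan [Ca] and Miller [Mi] computed the cohomology of $D(X)$. Cenkl and Porter [CP] described the Steenrod squares by equipping it with cup-$i$ products. Flynn-Connolly [FC] studied the $p$-adic version with $t=p$. He identified it as an $E_\infty$-algebra with a décalage of the cochains, and used it as a strictly commutative approximation from which Massey products can be extracted.

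The known cochain invariants that determine integral homotopy types carry more structure than a dg ring:

* Mandell [Ma2] uses $E_\infty$-algebras.
* Toën [To] uses cosimplicial rings.
* Richter and Sagave [RS] use commutative monoids in diagrams of complexes indexed by finite sets and injections.
* Fully faithful models use cosimplicial binomial rings (Horel [Ho]) or $E_\infty$-ring spectra with Frobenius data (Yuan [Yu]).

Steenrod operations prevent the cochain algebra itself from being strictly commutative. Richter and Sagave motivate their diagrams by observing that, for this reason, "it seems that we cannot hope for a strictly commutative model for the cochains of a space that determines the homotopy type". The same obstruction is the reason that [FC] seeks only an approximation.

### New results

*Finite type* means that each integral homology group is finitely generated.

**Theorem A.** *For connected nilpotent simplicial sets $X,Y$ of finite type, the following are equivalent.*

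1. *$X$ and $Y$ are weakly equivalent.*
2. *$D(X)$ and $D(Y)$ are connected by a zigzag of quasi-isomorphisms of commutative dg rings.*
3. *$D(X)$ and $D(Y)$ are equivalent as $E_\infty$-algebras over $\mathbb Z$.*

In (2) and (3), no compatibility with weights, with divided powers or with the action of $\Gamma$ is assumed.

From now on, "graded" refers to weights $w\ge 0$. Write $C(X;k)$ for the $E_\infty$ cochain algebra, and $C(X)=C(X;\mathbb Z)$.

**Theorem B.** *For every commutative ring $k$ there is a fully faithful functor $F$ from the $\infty$-category of $E_\infty$ $k$-algebras to that of graded $E_\infty$ $(k\otimes\Gamma)$-algebras, with a natural equivalence $D(X;k)\simeq F(C(X;k))$. In particular, for all simplicial sets $X,Y$,*

$$\mathrm{Map}^{\rm gr}_{k\otimes\Gamma}\big(D(Y;k),D(X;k)\big)\simeq \mathrm{Map}_k\big(C(Y;k),C(X;k)\big).$$

For $k=\overline{\mathbb F}_p$ and $Y$ connected nilpotent of finite type, this space is $\mathrm{Map}(X,Y^\wedge_p)$, by Mandell's theorem (M3) below.

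Let $\mathcal H$ be the category of strictly commutative graded dg $\Gamma$-algebras, localized at the quasi-isomorphisms. The next theorem holds whether or not one includes divided powers, on even elements of positive weight, in the structure.

**Theorem C.** *If $Y$ is connected nilpotent of finite type and $X$ is arbitrary, then $[X,Y]\to\mathcal H(D(Y),D(X))$ has a natural retraction. This map need not be surjective: the set $\mathcal H(D(S^3),D(S^2))$ is infinite.*

The hypotheses of Theorem A are those of Sullivan's and Mandell's theorems. We do not treat the dual coalgebra that Grothendieck also mentions.

### Method

The complex $D(X)$ is also used by Schommer-Pries and Stapleton [SS]. They realize a simplicial set as a superalgebraic space over a variable base ring, and obtain its forms as the functions on its space of superpoints. With divided power coordinates and simplices $\sum x_i=t$, a finite $X$ becomes a family over $\operatorname{Spec}\Gamma$, and $D(X)$ is its algebra of fully rigid $0|1$-dimensional field theories. They use this to represent cohomology groups. Theorem A says that these field theories, with their product and supersymmetry, determine the homotopy type of a finite nilpotent target.

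The point is to keep the whole family instead of specializing $t$. Forms and cochains differ only by modules built from $\mathbb Z=\Gamma/\Gamma_{>0}$. Modulo each prime, $\Gamma$ behaves like a ring of infinite depth along $\Gamma_{>0}$. So algebra maps extend uniquely from forms to cochains, as in Hartogs' theorem (§4). Without weights, the rational part of an equivalence could still have a pole at $t=0$. We exclude this by comparing it with the profinite part (§§5–6).

The idea of recovering a module $N$ from the high weights of $N\otimes\Gamma$ goes back to Grothendieck's "ombres des modules". The freeness argument in Lemma 4.1 is modelled on a familiar one for the Steenrod algebra [Mar]. Section 5 is Sullivan's algebraic group of homotopy equivalences [Su, §6], over a general $\mathbb Q$-algebra.

## 2. Conventions and quoted results

Complexes are cohomologically indexed, and tensor products of objects of derived categories are derived. For a graded module, $M(j)_w=M_{w-j}$.

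An $E_\infty$-algebra is a commutative algebra in the derived $\infty$-category [HA]. A commutative dg algebra functorially defines one, and quasi-isomorphisms become equivalences. We write $\mathrm{Map}_S$ for the space of maps of $E_\infty$ $S$-algebras.

The cochain algebra $C(X;k)$ is the homotopy limit over $X$ of the constant diagram $k$. If $X$ has finite type, then $C(X)\otimes S\simeq C(X;S)$ for every commutative ring $S$.

We use three theorems of Mandell. Let $Y$ be connected nilpotent of finite type.

* **(M1)** If $X$ is also nilpotent of finite type and $C(X)\simeq C(Y)$ as $E_\infty$-algebras, then $X\simeq Y$ [Ma2, Main Theorem].
* **(M2)** For every $X$, the map $[X,Y]\to\pi_0\mathrm{Map}_{\mathbb Z}(C(Y),C(X))$ has a natural retraction [Ma2, Introduction].
* **(M3)** The evaluation map $Y\to\mathrm{Map}_{\mathbb Z}(C(Y),\overline{\mathbb F}_p)$ is a $p$-completion [Ma1; Ma2, §1].

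## 3. Forms and cochains

We need an $E_\infty$ version of the Cartan–Miller theorem, analogous to the $p$-adic comparison in [FC]. For use in §7 we allow local coefficients.

Let $\mathcal K$ be a local system of commutative rings on $X$, viewed as a presheaf on the category of simplices $\sigma:\Delta^n\to X$. Define

$$D(X;\mathcal K)_w=\lim_\sigma\ \mathcal K(\sigma)\otimes D_{n,w},\qquad C(X;\mathcal K)=\operatorname*{holim}_\sigma\ \mathcal K(\sigma),$$

where the first limit is strict. For constant $\mathcal K$ these are the previous definitions.

**Proposition 3.1.** *There is a map of graded $E_\infty$ $\Gamma$-algebras*

$$\rho:D(X;\mathcal K)\to C(X;\mathcal K)\otimes\Gamma,$$

*natural in $(X,\mathcal K)$, which identifies $D(X;\mathcal K)_w$ with $\tau_{\le w}C(X;\mathcal K)$.*

*Proof.* In the coordinates $t,x_1,\dots,x_n$ we have

$$D_n=\Gamma\otimes\bigotimes_{i=1}^n\big(\mathbb Z\langle x_i\rangle\otimes\Lambda(dx_i)\big).$$

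Each of the last $n$ factors contracts onto $\mathbb Z$. So $\Gamma\to D_n$ is a chain homotopy equivalence in each weight. Limits of graded algebras are computed weight by weight, and we define $\rho$ by

$$D(X;\mathcal K)\to\operatorname*{holim}_\sigma\ \mathcal K(\sigma)\otimes D_n\xleftarrow{\ \simeq\ }\operatorname*{holim}_\sigma\ \mathcal K(\sigma)\otimes\Gamma\xleftarrow{\ \simeq\ }C(X;\mathcal K)\otimes\Gamma .$$

Fix $w$, and put $\mathcal F^q(\sigma)=\mathcal K(\sigma)\otimes D^q_{n,w}$. This vanishes for $q>w$. We claim that $\lim\mathcal F^q\simeq\operatorname{holim}\mathcal F^q$ for $q<w$.

Let $V_n=\bigoplus_{i=0}^n\mathbb Zx_i$, and let $\mathrm{Div}^j$ be the $j$-th divided power functor. Then

$$D^q_{\bullet,w}=\mathrm{Div}^{w-q}(V_\bullet)\otimes\Lambda^q(V_\bullet/\mathbb Zt).$$

The normalized complex of $V_\bullet$ is an isomorphism $\mathbb Z\to\mathbb Z$ in simplicial degrees $1,0$. Hence the identity of $V_\bullet$ is linearly simplicially homotopic to zero. Apply $\mathrm{Div}^{w-q}$ to this homotopy, and use the identity on the other factors. Since $w-q>0$, this contracts $k\otimes D^q_{\bullet,w}$ for every $k$. So this simplicial group is a contractible Kan complex.

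A local system is trivial on a simplex. Therefore, for each $\sigma$, every section of $\sigma^*\mathcal F^q$ over $\partial\Delta^n$ extends to $\Delta^n$. This says that $\mathcal F^q$ is a Reedy fibrant diagram of complexes. Over the opposite of a category of simplices, the limit of a Reedy fibrant diagram is its homotopy limit [Hi, §15.10]. The claim follows.

Consequently the cofibre of $\rho$ in weight $w$ is

$$\operatorname{cofib}\big(\lim\mathcal F^w\to\operatorname{holim}\mathcal F^w\big)[-w].$$

Its cohomology lies in degrees $>w$. The source of $\rho$ in weight $w$ lies in degrees $\le w$. This proves the proposition. ∎

## 4. Extending maps from forms to cochains

Regard $\mathbb Z$ as the $\Gamma$-module $\Gamma/\Gamma_{>0}$. Let $P=\mathbb Z[u]$, with $u$ of weight $-1$, and let $\Gamma$ act by

$$t^{[i]}u^m=\binom mi u^{m-i}.$$

Thus $t$ acts as $d/du$. Negative weights occur only in computations with $P$.

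**Lemma 4.1.** *We have $\mathbb Z\otimes^L_\Gamma P\simeq\mathbb Q[1]$, concentrated in weight $1$.*

*Proof.* Fix a prime $p$. As $\Gamma$ and $P$ are free abelian groups, the derived reduction of this complex modulo $p$ is $\mathbb F_p\otimes^L_{\Gamma/p}\mathbb F_p[u]$.

For $N=p^r$, the $t^{[i]}$ with $i<N$ span a subring $\Gamma_{p,r}$ of $\Gamma/p$, and these subrings exhaust $\Gamma/p$. Lucas' theorem gives

$$t^{[i]}u^{aN-1}=(-1)^i\,u^{aN-1-i}\quad\text{in }\mathbb F_p[u]\qquad(a\ge1,\ 0\le i<N).$$

So $\mathbb F_p[u]$ is free over $\Gamma_{p,r}$, with basis the $u^{aN-1}$. Passing to the colimit in $r$ gives $\mathrm{Tor}_j^{\Gamma/p}(\mathbb F_p,\mathbb F_p[u])=0$ for $j>0$. The group $\mathrm{Tor}_0$ also vanishes, because $u^m=\pm t^{[N-1-m]}u^{N-1}$ whenever $N>m+1$.

Thus every prime acts invertibly on $\mathbb Z\otimes^L_\Gamma P$, and this complex equals its rationalization. The latter is the cone of $d/du:\mathbb Q[u](1)\to\mathbb Q[u]$. This map is onto, and its kernel is $\mathbb Q$ in weight $1$. ∎

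We work in two settings: the derived $\infty$-category of graded $\Gamma$-modules, and that of ungraded $\Gamma$-modules. Call a module *negligible* if it lies in the localizing subcategory generated by the $\mathbb Z(j)$ with $j\ge0$ in the graded setting, or by $\mathbb Z$ in the ungraded setting. Call $M$ *local* if $\mathrm{RHom}(T,M)=0$ for every negligible $T$. In the graded setting, $\mathrm{RHom}$ means weight-preserving maps.

Locality can be tested on the generators and is preserved by homotopy limits. Forgetting weights, by taking their direct sum, preserves negligible modules.

**Lemma 4.2.**

(a) *For every complex $N$ of abelian groups, the graded module $N\otimes\Gamma$ is local.*

(b) *The ring $R=\prod_{w\ge0}\widehat{\mathbb Z}\,t^{[w]}$ is a local ungraded module. So is every module on which $t$ is invertible.*

*Proof.* Sending $t^{[w]}$ to the functional dual to $u^w$ identifies $\Gamma$ with the graded dual of $P$, as a $\Gamma$-module. Hence $N\otimes\Gamma$ is the graded $\mathrm{Hom}_{\mathbb Z}(P,N)$, and

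$$\mathrm{RHom}^{\rm gr}_\Gamma(\mathbb Z(j),N\otimes\Gamma)\simeq\mathrm{RHom}_{\mathbb Z}\big((\mathbb Z(j)\otimes^L_\Gamma P)_0,\,N\big).$$

By Lemma 4.1, $\mathbb Z(j)\otimes^L_\Gamma P$ is concentrated in weight $j+1\neq0$. This proves (a).

Similarly $R=\mathrm{Hom}_{\mathbb Z}(P,\widehat{\mathbb Z})$, so

$$\mathrm{RHom}_\Gamma(\mathbb Z,R)\simeq\mathrm{RHom}_{\mathbb Z}(\mathbb Q[1],\widehat{\mathbb Z})=0.$$

Finally, if $t$ is invertible on $M$, then it acts on $\mathrm{Ext}^*_\Gamma(\mathbb Z,M)$ both invertibly and by zero. ∎

**Lemma 4.3.** *In either setting, let $A\to A'$ be a map of $E_\infty$ $\Gamma$-algebras with negligible cofibre. Let $B$ be an $E_\infty$ $\Gamma$-algebra whose underlying module is local. Then $\mathrm{Map}_\Gamma(A',B)\to\mathrm{Map}_\Gamma(A,B)$ is an equivalence.*

*Proof.* Negligible modules are stable under tensoring with the free modules $\Gamma(w)$, $w\ge0$ (or with $\Gamma$, in the ungraded setting). These generate the category, so negligible modules form a tensor ideal.

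The Bousfield localization $L$ onto local modules inverts exactly the maps with negligible cofibre. It is therefore compatible with the tensor product. By [HA, 2.2.1.9], it induces a left adjoint to the inclusion of the $E_\infty$-algebras with local underlying module. Since $LA\to LA'$ is an equivalence, the lemma follows. ∎

### Proof of Theorem B

The graded modules $\Gamma(w)[-w]$, $w\ge0$, generate the connective part of a t-structure [HA, 1.4.4.11]. Let $\tau M\to M$ be the connective cover.

The generators, and hence all connective objects, have cohomology in degrees $\le w$ in each weight $w$. Moreover $\mathrm{RHom}(\Gamma(w)[-w],M)=M_w[w]$. So the cofibre of $\tau M\to M$ has cohomology in degrees $>w$ in each weight $w$. Thus

$$(\tau M)_w=\tau_{\le w}(M_w).$$

The generators include the unit and are closed under tensor products. Therefore $\tau$ induces a right adjoint to the inclusion of the algebras that are connective for this t-structure [HA, §2.2.1].

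For an $E_\infty$ $\mathbb Z$-algebra $B$, define

$$F(B)=\tau(B\otimes\Gamma).$$

Proposition 3.1 gives a natural equivalence $D(X;\mathcal K)\simeq F(C(X;\mathcal K))$. We claim:

$$\text{the cofibre }E\text{ of }F(B)\to B\otimes\Gamma\text{ is negligible.}\tag{4.1}$$

Indeed, $E_w=\tau_{>w}B$, so $H^q(E)$ is concentrated in weights $0\le w<q$. In particular it vanishes for $q\le0$. The weight filtration of $H^q(E)$ is finite. Its quotients are abelian groups placed in a single weight, and these are negligible. So each ordinary truncation $\tau_{\le q}E$ is negligible, and so is their colimit $E$.

Now consider the commutative square

$$\begin{array}{ccc}
\mathrm{Map}_{\mathbb Z}(B,B')&\longrightarrow&\mathrm{Map}^{\rm gr}_\Gamma(FB,FB')\\
\downarrow&&\downarrow\\
\mathrm{Map}^{\rm gr}_\Gamma(B\otimes\Gamma,B'\otimes\Gamma)&\longrightarrow&\mathrm{Map}^{\rm gr}_\Gamma(FB,B'\otimes\Gamma).
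\end{array}$$

The left map is an equivalence because $-\otimes\Gamma$ is left adjoint to taking weight zero. The right map is an equivalence by the universal property of $\tau$. The bottom map is an equivalence by (4.1) and Lemmas 4.2(a) and 4.3. Hence the top map is an equivalence, and $F$ is fully faithful.

A fully faithful functor remains so on undercategories. Since $F(k)=k\otimes\Gamma$, the theorem follows for every $k$. ∎

## 5. Rational equivalences in families

Let $X,Y$ be connected nilpotent of finite type. For a commutative ring $S$, let $I(S)$ be the set of homotopy classes of equivalences of $E_\infty$ $S$-algebras $C(Y;S)\to C(X;S)$. Base change makes $I$ a functor of $S$. It is a subfunctor of $\pi_0\mathrm{Map}_{\mathbb Z}(C(Y),C(X;S))$.

**Lemma 5.1.** *Suppose $I(\mathbb Q)\ne\emptyset$. There are an affine $\mathbb Q$-scheme $G$ and injections $I(S)\to G(S)$, natural in the $\mathbb Q$-algebra $S$, such that $I(\mathbb Q)\to G(\mathbb Q)$ is bijective.*

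We include a proof because we need rings $S$ that are not fields.

*Proof.* Over $\mathbb Q$, $E_\infty$-algebras are modelled by commutative dg algebras [HA, §7.1.4]. By hypothesis, $X$ and $Y$ have a common minimal model $M=\Lambda V$. It is finite-dimensional in each degree [BG]. Thus $I(S)$ is the set of dg $S$-algebra quasi-isomorphisms $M\otimes S\to M\otimes S$, modulo polynomial homotopies $M\to M\otimes S[s,ds]$.

*Step 1: such a quasi-isomorphism is an automorphism.* The complex $M\otimes S$ is chain homotopy equivalent to $H(M)\otimes S$. So the map is a chain homotopy equivalence, and remains one over each residue field of $S$. Over a field of characteristic zero, a quasi-isomorphism of minimal algebras is an isomorphism [FHT, Theorem 14.11]. Hence its determinant on each $M^q\otimes S$ is a unit.

Write $A(S)$ for the automorphism group of the dg $S$-algebra $M\otimes S$.

*Step 2: construction of $G$.* The finitely generated dg subalgebra $M_n=\Lambda V^{\le n}$ is preserved by automorphisms and by derivations of degree $\le0$. Its automorphisms form a linear algebraic group $A_n$, and $A=\lim A_n$. Put

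$$\mathfrak u_n=\{[d,i]: i\in\mathrm{Der}^{-1}(M_n)\}\subset\operatorname{Lie}A_n .$$

This subspace is invariant under conjugation, so it is a Lie ideal.

Choose an ordered homogeneous basis $v_1,v_2,\dots$ of $V^{\le n}$ such that $dv_j$ is a decomposable polynomial in the earlier generators. Modulo decomposables, $[d,i]v_j$ lies in the span of $v_1,\dots,v_{j-1}$. So $[d,i]$ acts nilpotently in each degree of $M_n$. It follows that $U_n(S)=\exp(\mathfrak u_n\otimes S)$ defines a closed normal unipotent subgroup of $A_n$.

Derivations of $M_n$ extend to $M_{n+1}$, so the restriction $U_{n+1}(S)\to U_n(S)$ is onto. The quotients $G_n=A_n/U_n$ are affine algebraic groups. Their limit $G=\lim G_n$ is an affine scheme.

*Step 3: homotopic automorphisms have the same image in $G(S)$.* Write a homotopy as $a_s+ds\cdot b_s$, with $a_0\in A(S)$. Then $a_s$ is a dg algebra map, $b_s$ is an $a_s$-derivation of degree $-1$, and

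$$\partial_sa_s=db_s+b_sd.$$

Integrating in $s$ shows that $a_s$ is chain homotopic to $a_0$. By Step 1, $a_s\in A(S[s])$. Now

$$(\partial_sa_s)a_s^{-1}=[d,\,b_sa_s^{-1}]$$

restricts on $M_n$ to an element of $\mathfrak u_n\otimes S[s]$. The image of $a_s$ in $G_n(S[s])$ therefore has zero logarithmic derivative. In a faithful matrix representation of $G_n$, its entries have zero derivative, so they are constant.

*Step 4: automorphisms with the same image are homotopic.* It suffices to show that an element $a$ of the kernel of $A(S)\to G(S)$ is homotopic to the identity. We have $a=e^\theta$, where $\theta$ restricts on each $M_n$ to some $[d,i_n]$.

The possible $i_n$ form a coset of $Z_n\otimes S$, where $Z_n$ is the kernel of $[d,-]$ on $\mathrm{Der}^{-1}(M_n)$. Each $Z_n$ is finite-dimensional over $\mathbb Q$, so the tower $(Z_n\otimes S)$ is Mittag-Leffler. We can therefore choose the $i_n$ compatibly, which gives $\theta=[d,i]$. Then

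$$e^{s\theta}+ds\cdot i\,e^{s\theta}$$

is a homotopy from the identity to $a$.

Steps 3 and 4 give the natural injection $I(S)\to G(S)$.

*Step 5: rational points.* A torsor under a unipotent group over $\mathbb Q$ has a rational point. So each $A_n(\mathbb Q)\to G_n(\mathbb Q)$ is onto. Given $(g_n)\in G(\mathbb Q)$, choose lifts $a_n$. Inductively, correct $a_{n+1}$ by an element of $U_{n+1}(\mathbb Q)$ so that it restricts to $a_n$. This gives a lift in $A(\mathbb Q)$. ∎

## 6. Proof of Theorem A

By Proposition 3.1, $D$ takes weak equivalences to quasi-isomorphisms. So (1) implies (2), and (2) clearly implies (3). Assume (3), and let $\varphi:D(Y)\to D(X)$ be an equivalence. All modules in this section are ungraded.

**Step 1: we may assume that $\varphi$ is $\Gamma$-linear.** Since $X$ is connected, $H^0D(X)=\Gamma$. There is no cohomology in negative degrees. So the unit $\Gamma\to D(X)$ is the ordinary connective cover $\tau_{\le0}D(X)\to D(X)$, and likewise for $Y$. Connective covers of $E_\infty$-algebras are functorial. Hence $\varphi$ fits into a commutative square with the two units and a ring automorphism $\lambda$ of $\Gamma$.

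Rationalizing shows that $\lambda(t)=at+b$. Here $a,b\in\mathbb Z$, since $\lambda(t)\in\Gamma$. The same applies to $\lambda^{-1}$, so $a=\pm1$. The constant term $b^n/n!$ of $\lambda(t^{[n]})$ is an integer for all $n$, so $b=0$.

If $a=-1$, compose $\varphi$ with the automorphism of $D(X)$ that is $(-1)^w$ in weight $w$. Now $\varphi$ is an equivalence of $E_\infty$ $\Gamma$-algebras.

**Step 2: base change.** For a commutative $\Gamma$-algebra $S$, let $\iota_X$ be the composite

$$D(X)\xrightarrow{\ \rho\ }C(X)\otimes\Gamma\to C(X;S).$$

Suppose $S$ is local as a $\Gamma$-module, in the sense of §4. Then so is $C(X;S)$, being a homotopy limit of copies of $S$. By (4.1) and Lemma 4.3, restriction along $\iota_Y$ gives equivalences

$$\mathrm{Map}_S\big(C(Y;S),C(X;S)\big)\simeq\mathrm{Map}_\Gamma\big(C(Y)\otimes\Gamma,C(X;S)\big)\simeq\mathrm{Map}_\Gamma\big(D(Y),C(X;S)\big).$$

So there is a unique homotopy class of $S$-algebra maps $f_S:C(Y;S)\to C(X;S)$ with

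$$f_S\,\iota_Y\simeq\iota_X\,\varphi.$$

By uniqueness, the same construction for $\varphi^{-1}$ gives an inverse of $f_S$. Thus $f_S\in I(S)$. Uniqueness also shows that the classes $f_S$ are compatible with base change between such $\Gamma$-algebras.

**Step 3: there is no pole at $t=0$.** Put $K=\widehat{\mathbb Z}\otimes\mathbb Q$ and $K((t))=K[[t]][t^{-1}]$. With $R$ as in Lemma 4.2, we have maps of $\Gamma$-algebras

$$R\longrightarrow K[[t]]\ \subset\ K((t))\ \supset\ \mathbb Q[t^{\pm1}].$$

By Lemma 4.2(b), Step 2 applies to $R$, to $\mathbb Q[t^{\pm1}]$ and to $K((t))$. So $f_R$ and $f_{\mathbb Q[t^{\pm1}]}$ have the same image in $I(K((t)))$.

Setting $t=1$ in $f_{\mathbb Q[t^{\pm1}]}$ shows that $I(\mathbb Q)\neq\emptyset$, so Lemma 5.1 applies. The class $f_{\mathbb Q[t^{\pm1}]}$ and the image of $f_R$ in $I(K[[t]])$ define ring homomorphisms

$$\alpha:\mathcal O(G)\to\mathbb Q[t^{\pm1}],\qquad\beta:\mathcal O(G)\to K[[t]]$$

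which agree in $K((t))$. Both therefore take values in

$$\mathbb Q[t^{\pm1}]\cap K[[t]]=\mathbb Q[t].$$

Setting $t=0$ gives a point of $G(\mathbb Q)$, and hence a class $g\in I(\mathbb Q)$.

Let $h\in I(\widehat{\mathbb Z})$ be the image of $f_R$ under the constant term map $R\to\widehat{\mathbb Z}$. The images of $g$ and $h$ in $G(K)$ both equal $\beta|_{t=0}$. By the injectivity in Lemma 5.1, $g$ and $h$ agree in $I(K)$.

**Step 4: gluing.** The sequence $0\to\mathbb Z\to\widehat{\mathbb Z}\oplus\mathbb Q\to K\to0$ is exact. So $C(X)$ is the homotopy pullback

$$C(X;\widehat{\mathbb Z})\times_{C(X;K)}C(X;\mathbb Q).$$

Representatives of $h$ and $g$, together with a homotopy between them over $K$, define an $E_\infty$ map $f:C(Y)\to C(X)$. Its base change to $\widehat{\mathbb Z}$ is $h$, which is an equivalence. Since $\widehat{\mathbb Z}$ is faithfully flat over $\mathbb Z$, the map $f$ is an equivalence. By (M1), $X\simeq Y$. ∎

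**Example 6.1 (commutativity is essential).** Take $X=\Sigma\mathbb{CP}^2$ and $Y=S^3\vee S^5$. Both have free reduced cohomology, of rank one in degrees $3$ and $5$. A transferred $A_\infty$-operation $m_r$, $r\ge2$, on reduced cohomology lands in degrees at least $3r+2-r\ge6$, so it vanishes. Hence $C(X)\simeq C(Y)$ as associative algebras.

The functor $\tau(-\otimes\Gamma)$ is lax monoidal, so $D(X)$ and $D(Y)$ are quasi-isomorphic as associative dg rings. By Theorem A they are not quasi-isomorphic as commutative dg rings. Thus a strictly commutative dg ring detects the difference made by $Sq^2$.

## 7. Proof of Theorem C

By Theorem B we have natural maps

$$\mathcal H(D(Y),D(X))\to\pi_0\mathrm{Map}^{\rm gr}_\Gamma(D(Y),D(X))\cong\pi_0\mathrm{Map}_{\mathbb Z}(C(Y),C(X)),$$

which take $D(f)$ to $C(f)$. Composing with (M2) gives the retraction.

Mandell showed that there are $E_\infty$ maps $C(S^3)\to C(S^2)$ that do not come from maps of spaces [Ma2]. We realize infinitely many of them by strict zigzags that preserve divided powers. The following ring is suggested by torsors under the Hilbert additive group of [To].

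**Lemma 7.1.** *For each prime $p$ there is a torsion-free commutative ring $O$ with an automorphism $T$ such that:*

(a) *the sequence $0\to\mathbb Z\to O\xrightarrow{T-1}O\to0$ is exact;*

(b) *there is a ring map $O\to\overline{\mathbb F}_p$ that intertwines $T$ with Frobenius.*

*Proof.* Let $W=W(\overline{\mathbb F}_p)$ be the ring of Witt vectors, with Frobenius $\psi$. The map $\psi-1$ is surjective on $W$, and its kernel on $W[1/p]$ is $\mathbb Q_p$. Choose $\xi\in W$ with $\psi\xi=\xi+1$, and put

$$O=\{f\in\mathbb Q[x]: f(\mathbb Z)\subset\mathbb Z[1/p],\ f(\xi)\in W\},\qquad (Tf)(x)=f(x+1).$$

We have $(T^{\pm1}f)(\xi)=\psi^{\pm1}(f(\xi))$. So $T$ is an automorphism of $O$, and $f\mapsto f(\xi)\bmod p$ gives (b).

The invariants of $T$ are the constants in $\mathbb Z[1/p]\cap W=\mathbb Z$. Given $f\in O$, choose $g\in\mathbb Q[x]$ with $g(x+1)-g(x)=f(x)$ and $g(0)=0$. Then $g(\mathbb Z)\subset\mathbb Z[1/p]$. Also $(\psi-1)g(\xi)=f(\xi)\in W$, so

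$$g(\xi)\in W+\mathbb Q_p=W+\mathbb Z[1/p].$$

Subtracting a constant in $\mathbb Z[1/p]$ puts $g$ in $O$. This proves (a). ∎

Let $N=S^2\times S^1$, with projection $\pi:N\to S^2$. Let $\mathcal K\to\mathcal L$ be the map of local systems on $N$ given by $O\to\overline{\mathbb F}_p$, with monodromy $T$ and Frobenius respectively around $S^1$.

By (a), $\pi^*:C(S^2)\to C(N;\mathcal K)$ is an equivalence. By Proposition 3.1, $\pi^*:D(S^2)\to D(N;\mathcal K)$ is a quasi-isomorphism.

Take a Kan model of $S^3$, and for each $m\in\mathbb Z$ choose a map $c_m:N\to S^3$ of degree $m$. The zigzag

$$D(S^3)\xrightarrow{\ c_m^*\ }D(N;\mathcal K)\xleftarrow[\ \simeq\ ]{\ \pi^*\ }D(S^2)$$

defines a morphism $e_m$ of $\mathcal H$.

These three algebras are torsion-free. They contain $a^n/n!$ for every even element $a$ of positive weight: this holds for monomials in $O\otimes D_n$, hence for their sums, and hence for compatible families of forms. The maps automatically preserve these divided powers. So $e_m$ is defined in both versions of $\mathcal H$.

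Suppose $e_m=e_{m'}$. Since $F$ is fully faithful, $c_m$ and $c_{m'}$ induce homotopic $E_\infty$ maps $C(S^3)\to C(N;\mathcal K)$. They therefore give the same component of

$$\mathrm{Map}_{\mathbb Z}\big(C(S^3),C(N;\mathcal L)\big)\simeq\operatorname*{holim}_\sigma\ \mathrm{Map}_{\mathbb Z}\big(C(S^3),\mathcal L(\sigma)\big).$$

The maps

$$S^3\to\mathrm{Map}_{\mathbb Z}(C(S^3),\mathbb Z)\to\mathrm{Map}_{\mathbb Z}(C(S^3),\mathcal L(\sigma))$$

form a natural transformation out of a constant diagram. By (M3), each of them is a $p$-completion. By functoriality of completion, the target diagram is equivalent to the constant diagram $(S^3)^\wedge_p$.

The homotopy limit is therefore $\mathrm{Map}(N,(S^3)^\wedge_p)$, and the point defined by $c_m$ is the composite of $c_m$ with completion. Its class in

$$[N,(S^3)^\wedge_p]=H^3(N;\mathbb Z_p)=\mathbb Z_p$$

is $m$. Hence $m=m'$. The $e_m$ are thus pairwise distinct, while $[S^2,S^3]$ has one element. ∎
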